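# Uniqueness and cooperations of BP⟨n⟩ at all heights and all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lee's conjecture that the 2-local spectrum $BP\langle n\rangle$ is determined by its mod 2 cohomology for every $n$. For $n\ge4$ this was open even after 2-completion. The proof rests on a vanishing line for operations on $BP\langle n\rangle$, optimal at $p=2$, which we obtain by reducing height $n$ to lightning flash modules of height one. The same estimate gives a splitting of $BP\langle n\rangle\wedge BP\langle n\rangle$ into finite $BP\langle n\rangle$-modules at every height and prime. Such a splitting was known for $n\le2$.

## 1. Introduction

Fix a prime $p$. All spectra, including $MU$, are $p$-local. *Finite type* means bounded below with finitely generated homotopy groups. Let $\mathcal A$ be the Steenrod algebra and $E(n)=\Lambda(Q_0,\dots,Q_n)$, so that $H^*BP\langle n\rangle=\mathcal A/\!/E(n)$.

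### Previous results

**Uniqueness.** Adams and Priddy [AP] proved that $BP\langle1\rangle$ is determined by its cohomology. Angeltveit and Lind [AL] stated the $p$-complete analogue for all $n$. Lee [Le] found an error in their estimate. He gave a repair, also suggested by Angeltveit, and proved the $p$-local statement.

The repair covers odd primes. At $p=2$ it gives uniqueness only for $n\le3$, and a vanishing line for self-maps only for $n\le2$. The remaining cases are [Le, Conjecture 1.5]. Lee also asks for the optimal slope of the line, and whether the Adams spectral sequence for maps $BP\langle n\rangle\to BP\langle m\rangle$, $m\le n$, degenerates [Le, Questions 1.14 and 1.15].

**Splitting.** Mahowald [Ma] and Kane [Ka] split $bo\wedge bo$ and $BP\langle1\rangle\wedge BP\langle1\rangle$ using Brown–Gitler spectra. Building on Culver [Cu], Tatum [Ta] split $BP\langle2\rangle\wedge BP\langle2\rangle$ after $p$-completion. She notes that the obstructions are unresolved for $n=3$, and that for $n>3$ the necessary Brown–Gitler spectra are not known to exist.

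### New results

**Theorem A.** For every $p$ and every $n\ge0$,
$$\operatorname{Ext}^{s,t}_{\mathcal A}(H^*BP\langle n\rangle,H^*BP\langle n\rangle)=0$$
if $t-s$ is odd and $(t-s)+(2p-2)s>1-2p^{n+1}$. For $p=2$ and $n\ge1$, the boundary line contains nonzero classes with arbitrarily large $s$.

**Theorem B.** Let $X$ be a $p$-local spectrum of finite type. Every $\mathcal A$-module isomorphism $H^*BP\langle n\rangle\cong H^*X$ is induced by an equivalence $X\simeq BP\langle n\rangle$. In particular, the spectrum $BP/(v_{n+1},v_{n+2},\dots)$ does not depend on the choice of generators.

The new cases of Theorem B are $p=2$, $n\ge4$. Lee already proved the vanishing line for $m<n$. So Theorems A and B settle his conjecture, and they answer his slope question at $p=2$. His degeneration question has a negative answer.

**Theorem C.** If $2p-1\le m\le n$, the Adams spectral sequence for maps $BP\langle n\rangle\to BP\langle m\rangle^\wedge_p$ does not degenerate at $E_2$.

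Recall that $H_*BP\langle n\rangle$ has a basis of monomials in classes $x_j$ ($j\ge1$) and $\tau_m$ ($m>n$), square-free in the $\tau_m$. Here $|x_j|=2p^j-2$ and $|\tau_m|=2p^m-1$. At $p=2$ take $x_j=\bar\xi_j^2$ and $\tau_m=\bar\xi_{m+1}$. Give $x_j$ and $\tau_j$ *weight* $p^j$.

**Theorem D.** For $n\ge-1$ and $k\ge0$ there is a finite $MU$-module $\mathcal B_n(k)$ with one cell for each such monomial of weight at most $k$. For $n\ge0$ these modules have the following properties.

1. There are maps $\mathcal B_n(k)\to\mathcal B_n(k+1)$ whose colimit is equivalent to the $MU$-module $MU\wedge BP\langle n\rangle$ after $p$-completion.
2. Let $E$ be a connective $\mathbb E_1$-$MU$-algebra of finite type whose unit extends to a map of spectra $BP\langle n\rangle\to E$. Then there is an equivalence of $p$-local $E$-modules
$$E\wedge BP\langle n\rangle\simeq\bigvee_{k\ge0}\Sigma^{2(p-1)k}\,E\wedge_{MU}\mathcal B_{n-1}(k).$$

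By Theorem B, part 2 applies to every $\mathbb E_1$-$MU$-algebra form of $BP\langle m\rangle$ with $m\le n$. Such forms exist for all $m$ [HW]. We do not claim that the modules $\mathcal B_n(k)$ come from finite spectra.

### Method

We use the strategy by which Morris, Petersen and Tatum [MPT] split motivic cooperations at height one without Brown–Gitler spectra. One decomposes homology by weight, computes Ext through lightning flash modules, and lifts the resulting algebraic map in a category of modules.

Lightning flashes exist only at height one. Our main new step is a splitting principle. After factoring the additive polynomial $\sum_{i\le n}v_iZ^{p^i}$ into $n$ additive polynomials of degree $p$, the height $n$ complex is filtered by products of $n$ lightning flashes.

## 2. The algebraic estimate

Let $S=\mathbb F_p[v_0,\dots,v_n]$, and consider the Koszul complex
$$K=S[x_1,x_2,\dots]\otimes\Lambda(\tau_{n+1},\tau_{n+2},\dots),\qquad d\tau_m=f_m:=\sum_{i=0}^n v_i\,x_{m-i}^{p^i}.$$
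Each $\tau_m$ has cohomological degree $-1$. Give $S$ weight $0$. The weight $k$ part $K_k$ is a bounded complex of finite free $S$-modules. Put $C_k=\operatorname{Hom}_S(K_k,S)$.

We use a further grading, the *level*, in which $v_i$, $x_j$ and $\tau_m$ have levels $p^i$, $-1$ and $0$. The differential preserves it.

**Theorem 2.1.** If $i\ge1$ and $H^i(C_k)$ is nonzero in level $\lambda$, then
$$(p-1)\lambda\le k-p^{n+1}-(i-1).$$

We begin with height one. Let $L(u)$ be the weight $u$ part of the Koszul complex on
$$a\xi_j+b\xi_{j-1}^p\in\mathbb F_p[a,b][\xi_0,\xi_1,\dots]\qquad(j\ge1),$$
where $\xi_j$ has weight $p^j$. The next lemma is the sheaf form of the lightning flash decomposition used in [MPT], which goes back to Adams.

**Lemma 2.2.** On $\operatorname{Spec}\mathbb F_p[a,b]\setminus\{0\}$, the complex $L(u)$ resolves the trivial line bundle generated by $g=a^{-\nu}\xi_0^u$, where $\nu=\nu_p(u!)$.

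*Proof.* After inverting $a$, the sequence is regular with quotient $\mathbb F_p[a^{\pm1},b][\xi_0]$. In this quotient
$$\xi_j=(-b/a)^{(p^j-1)/(p-1)}\xi_0^{p^j}.$$

After inverting $b$, the leading monomials $\xi_{j-1}^p$ are pairwise coprime. So the sequence is again regular, and the quotient is free on the monomials $\prod\xi_j^{u_j}$ with $0\le u_j<p$. Exactly one of these has weight $u$. By Legendre's formula it equals $(-b/a)^\nu\xi_0^u$ on the overlap. Thus $g$ generates on both charts. ∎

Consequently the hypercohomology of $L(u)$ on the punctured plane has basis
$$a^{-\alpha}b^{-\beta}g,\qquad\text{with }\alpha,\beta\le0\text{ in }H^0\text{ and }\alpha,\beta\ge1\text{ in }H^1.\tag{2.1}$$

*Proof of Theorem 2.1.*

**Step 1: duality.** Put
$$\mathfrak m=(v_0,\dots,v_n),\qquad U=\operatorname{Spec}S\setminus\{\mathfrak m\},\qquad D=\lambda+1+p+\dots+p^n.$$
We must show $(p-1)D\le k-i$. Some monomial of weight $k$ contains $i$ factors $\tau_m$, so $k\ge pi$. It therefore suffices to prove that
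$$D\le k/p,\qquad\text{or else}\qquad i=1\ \text{ and }\ (p-1)D<k.\tag{2.2}$$

The only nonzero local cohomology group of $S$ is
$$H^{n+1}_{\mathfrak m}(S)=(v_0\cdots v_n)^{-1}\mathbb F_p[v_0^{-1},\dots,v_n^{-1}].$$
Taking the coefficient of $(v_0\cdots v_n)^{-1}$ identifies $K_k\otimes_SH^{n+1}_{\mathfrak m}(S)$ with the graded dual of $C_k$. Hence the middle term of the exact sequence
$$H^{n-i}(U,K_k)\to H^{n+1-i}_{\mathfrak m}(K_k)\to H^{n+1-i}(K_k)$$
is nonzero in level $-D$.

Every monomial of $K_k$ has level at least $-k/p$. So (2.2) holds if the right-hand term is nonzero in level $-D$. We may therefore assume that the left-hand term is nonzero there. This forces $n\ge1$, since for $n=0$ and $k>0$ the complex $K_k$ is acyclic on $U$.

**Step 2: a splitting principle.** Let $T=\mathbb F_p[a_1,b_1,\dots,a_n,b_n]$ and $\phi_r(Z)=a_rZ+b_rZ^p$. Define $S\to T$ by
$$\sum_{j=0}^nv_jZ^{p^j}=\phi_1\circ\dots\circ\phi_n(Z).$$
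Grade $T$ by $\mathbb Z^n$, with basis $\mathbf e_1,\dots,\mathbf e_n$ and $\mathbf e_0=0$, setting
$$\deg a_r=\mathbf e_r-\mathbf e_{r-1},\qquad\deg b_r=p\mathbf e_r-\mathbf e_{r-1}.$$
Then $v_j$ has degree $p^j\mathbf e_n$. A composite of nonzero polynomials of this kind over a field is nonzero. So the preimage of $U$ is $\widetilde U=(\mathbb A^2\setminus0)^n$.

We claim that $S\to T$ is a split injection of graded $S$-modules. It is injective because, over $\overline{\mathbb F}_p$, every separable additive polynomial of degree $p^n$ factors in this way: choose a complete flag in its space of roots.

Let $T^0\subset T$ be the summand with degrees in $\mathbb Z\mathbf e_n$. It is spanned by the monomials $\prod a_r^{\alpha_r}b_r^{\beta_r}$ with
$$\alpha_r+p\beta_r=\alpha_{r+1}+\beta_{r+1}\qquad(r<n).$$
It is a normal affine semigroup ring, hence Cohen–Macaulay by Hochster's theorem [Ho].

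A nonconstant monomial of $T^0$ lies in $\bigcap_r(a_r,b_r)=\sqrt{\mathfrak mT}$. So a power of it lies in $\mathfrak mT\cap T^0=\mathfrak mT^0$. By graded Nakayama, $T^0$ is finite over $S$. A graded Cohen–Macaulay ring that is finite over a polynomial subring is free over it, and $1$ is part of a basis. This proves the claim.

Using the Čech complex on $v_0,\dots,v_n$, we conclude that $H^{n-i}(\widetilde U,T\otimes_SK_k)$ is nonzero in degree $-D\mathbf e_n$.

**Step 3: filtering by lightning flashes.** For $1\le r\le n$ introduce

- polynomial variables $x_{r,j}$ for $j\ge n-r+1$, of weight $p^j$ and degree $-\mathbf e_r$;
- exterior variables $\tau_{r,j}$ for $j\ge n-r+2$, of weight $p^j$ and degree $-\mathbf e_{r-1}$.

Form the Koszul complex $\widetilde K$ over $T$ with
$$d\tau_{r,j}=a_rx_{r,j}+b_rx_{r,j-1}^p-x_{r-1,j},\qquad x_{0,j}:=0.$$
Put $x_j=x_{n,j}$. The equations with $r\ge2$ eliminate all the other variables: $x_{r,j}$ becomes the coefficient of $Z^{p^j}$ in $\phi_{r+1}\circ\dots\circ\phi_n(\sum_l x_lZ^{p^l})$. Then $d\tau_{1,m}$ becomes $f_m$. Thus $\widetilde K$ is quasi-isomorphic to $T\otimes_SK$, compatibly with weight and degree.

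For a monomial of $\widetilde K_k$, let $k_r=p^{n-r+1}u_r$ be the total weight of its variables with first index $r$. The term $-x_{r-1,j}$ of the differential lowers $\sum rk_r$, and the other terms preserve every $k_r$. So $\widetilde K_k$ has a finite filtration whose quotients are sums of external products
$$L(u_1)\boxtimes\dots\boxtimes L(u_n),\qquad k_1+\dots+k_n=k.$$

By the Künneth formula, some product of $n$ basis elements (2.1) has degree $-D\mathbf e_n$ and cohomological degree $n-i$. Exactly $i$ of its factors lie in $H^0$. Call their indices *marked*.

**Step 4: counting degrees.** Write $\nu_r=\nu_p(u_r!)$. The $r$-th factor has degree
$$(\nu_r+\alpha_r+\beta_r)\mathbf e_{r-1}-D_r\mathbf e_r,\qquad D_r:=u_r+\nu_r+\alpha_r+p\beta_r.$$
Hence $D_n=D$, and $D_{r-1}=\nu_r+\alpha_r+\beta_r$ for $r\ge2$. Put $\delta_r=p^{n-r}D_r$. We have three inequalities.

- **(a)** If $r$ is marked, then $D_r\le u_r+\nu_r$. So $\delta_r\le k_r/(p-1)$, strictly if $k_r>0$.
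- **(b)** If $r\ge2$ is marked, then $D_r=D_{r-1}+u_r+(p-1)\beta_r$. So $\delta_r\le(\delta_{r-1}+k_r)/p$.
- **(c)** If $r\ge2$ is unmarked, then $D_r=pD_{r-1}+u_r-(p-1)(\nu_r+\alpha_r)$. So $\delta_r<\delta_{r-1}+k_r/p$.

By (a) and (c), we have $\delta_r\le(k_1+\dots+k_r)/(p-1)$ from the first marked index onward. At $r=n$ this is strict. Indeed, use (c) if $n$ is unmarked, and use (a) together with $k>0$ if $n$ is marked. Thus $(p-1)D<k$.

If $i\ge2$, then (b) gives $\delta_r\le(k_1+\dots+k_r)/p$ at the second marked index. By (b) and (c) this bound persists, so $D\le k/p$. This proves (2.2). ∎

## 3. Proofs of Theorems A and B

On $H_*BP\langle n\rangle$, the $Q_i$ act as derivations with $Q_ix_j=0$ and $Q_i\tau_m=x_{m-i}^{p^i}$. Change of rings and the Koszul resolution give the standard identification [Le, §§2–3]
$$\operatorname{Ext}_{\mathcal A}(H^*BP\langle n\rangle,H^*BP\langle n\rangle)\cong\bigoplus_{k,i}H^i(C_k).$$
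Here $s$ is the polynomial degree in the $v_j$, and $v_j$ has stem $2p^j-2$. These groups are finite in each bidegree, so the Adams spectral sequences below converge strongly.

*Proof of Theorem A.* Consider a monomial cochain in $C_k^i$ of level $\lambda$ and filtration $s$. Adding degrees gives
$$t-s=2\lambda-2s-2k+i,\qquad\lambda\ge s.$$
If $t-s$ is odd, then $i\ge1$. For a nonzero cohomology class, Theorem 2.1 gives
$$t-s\le2-i-2p^{n+1}-2s-2(p-2)\lambda\le1-2p^{n+1}-(2p-2)s.$$

For sharpness let $p=2$, $n\ge1$, $M>n$ and $s=2^{M-n}-2$. The cocycle $v_n^s\tau_M^*$ has stem $1-2^{n+2}-2s$. Suppose it is the coboundary of $\phi\in C^0_{2^M}$.

Set $v_0=\dots=v_{n-2}=0$, and write $a=v_{n-1}$, $b=v_n$ and $c_j=\phi(x_j^{2^{M-j}})$. For $n<m<M$ and $q=2^{M-m}$, the equation $\phi(f_m^q)=0$ reads
$$a^qc_{m-n+1}=b^qc_{m-n}.$$
These exponents $q$ sum to $s$, so $b^s$ divides $c_{M-n}$. But $\phi(f_M)=b^s$ reads $ac_{M-n+1}+bc_{M-n}=b^s$, which is impossible modulo $a$. ∎

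*Proof of Theorem B.* Write $R=BP\langle n\rangle$. By Theorem A, the Adams spectral sequence for maps $X\to R^\wedge_p$ is zero in stem $-1$. So the given isomorphism is a permanent cycle, and it lifts to an equivalence $f:X^\wedge_p\simeq R^\wedge_p$.

To remove the completion we use two results of Lee, both valid at every prime.

- [Le, Theorem 1.10]. If $[R,R]\otimes\mathbb Q\to\prod_{j\le N}\operatorname{End}(\pi_jR\otimes\mathbb Q)$ is onto for all $N$, then $f/p$ lifts to an equivalence $X\simeq R$.
- [Le, Theorem 1.12, with $m=n$]. Suppose the vanishing statement of Theorem A holds with some positive constant in place of $2p-2$. Then for each monomial $v^e\in\pi_dR$ there is a map $R\to\Sigma^dR$ sending $v^e$ to a power of $p$ and the other monomials of degree $d$ to zero.

Theorem A supplies the hypothesis of the second result. Compose its maps with multiplication by monomials of degree $d$. The resulting self-maps vanish on $\pi_{<d}R$ and span $\operatorname{End}(\pi_dR\otimes\mathbb Q)$. Induction on $N$ now gives the hypothesis of the first result. ∎

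## 4. Proof of Theorem C

From now on the $v_i\in BP_*$ are the Araki generators, $v_0=p$, and $I=(v_0,v_1,\dots)$.

The $E_2$-term is computed by the complexes $C_k$ with $v_{m+1},\dots,v_n$ set to zero. Put $y_i=x_{n+1-i}^{p^i}$. For $J\subset\{1,\dots,2p-1\}$, let $J^c$ be its complement, and write $y_J=\prod_{i\in J}y_i$ and $v_J=\prod_{i\in J}v_i$. Define
$$\phi=\sum_{|J|=p}v_{J^c}\,(y_J)^*\in C^0_{p^{n+2}}.$$

This is a cocycle. If $|J|=p-1$, then $\phi(f_{n+1}y_J)=p\,v_{J^c}=0$. The other monomial multiples of $f_{n+1}$ contain no $y_J$ with $|J|=p$, and neither does $f_{n+2}$.

Suppose $\phi$ is a permanent cycle. A map detected by $\phi$ induces a $BP_*$-linear map
$$\Theta:BP_*BP\to BP_*BP\langle n\rangle\to\mathbb Z_p[v_1,\dots,v_m],$$
which kills all multiples of $\eta_R(v_{n+1})$. The Adams spectral sequence for maps $BP\to BP\langle m\rangle^\wedge_p$ collapses, and its filtration is the $I$-adic filtration on such functionals. By naturality, $\Theta(t^e)\in I^{p-1}$ has leading term $\phi(x^e)$.

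The right unit formula $\sum^Ft_i\,\eta_R(v_j)^{p^i}=\sum^Fv_i\,t_j^{p^i}$ [Ra, Appendix A2] lets us write
$$\eta_R(v_{n+1})=\sum_{i=0}^{n+1}v_iY_i,\qquad Y_i\equiv t_{n+1-i}^{p^i}\pmod I.$$
For $|J|\le p$, let $c(J)\in\mathbb Z_p$ be the coefficient of $v_{J^c}$ in $\Theta(Y_0^{p-|J|}Y_J)$. Put $N_j=\sum_{|J|=j}c(J)$. When $|J|=p$ we have $c(J)\equiv1\pmod p$. Therefore
$$N_p\equiv\binom{2p-1}{p}\equiv1\pmod p.$$

For $|J|<p$, take the coefficient of $v_{J^c}$ in $\Theta(\eta_R(v_{n+1})Y_0^{p-1-|J|}Y_J)=0$. This gives
$$p\,c(J)+\sum_{i\in J^c}c(J\cup\{i\})=0.$$
Summing over $|J|=j$ gives $pN_j+(j+1)N_{j+1}=0$. Hence $p!\,N_p=(-p)^pN_0$, so $p$ divides $N_p$. This is a contradiction. ∎

## 5. Brown–Gitler modules over MU

### Polynomial algebras and quotients

Periodic complex bordism provides a symmetric monoidal functor $\mathbb Z\to\operatorname{Pic}(MU)$, $j\mapsto\Sigma^{2j}MU$. So we can adjoin polynomial or Laurent variables of even degree to an $\mathbb E_\infty$-$MU$-algebra, with any auxiliary grading. It also follows that suspending the $k$-th piece of a graded $MU$-module by $2jk$ is a symmetric monoidal operation.

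Below, $P$ and $P'$ are $\mathbb E_\infty$-rings whose homotopy rings are domains concentrated in even degrees. For a sequence $f$ of homogeneous elements of $P_*$, let $P/f$ be the smash product over $P$ of the cofibres $P/f_i$. The sequence need not be regular. The following facts are standard; compare [St].

**Lemma 5.1.**

1. Every element of the ideal $(f)$ acts nullhomotopically on $P/f$.
2. If every $g_i$ acts nullhomotopically on a $P$-module $Y$, then $Y\to Y\wedge_PP/g$ has a $P$-linear retraction.
3. Let $P=A[y_1,y_2,\dots]$, and let $P'$ be an $\mathbb E_\infty$-$A$-algebra. Suppose an $A_*$-algebra map $\varphi:P_*\to P'_*$ sends $f$ into $(f')$. Then there is an $A$-module map $P/f\to P'/f'$ taking the class of each $c\in P_*$ to the class of $\varphi(c)$.

*Proof.* (1) Multiplication by $f_i$ on $P/f_i$ is null on the bottom cell. It therefore comes from $\pi_{2|f_i|+1}(P/f_i)$, which is zero if $f_i\ne0$.

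(2) Each map $Y/(g_1,\dots,g_{j-1})\to Y/(g_1,\dots,g_j)$ has a retraction. Compose these and pass to the telescope.

(3) The $P'[y]$-module $Y=P'[y]/(f',\,y_j-\varphi(y_j))$ is equivalent to $P'/f'$ as a $P'$-module. By (1), each $f_i$ acts nullhomotopically on $Y$. By (2), we obtain $P/f\to Y/f\to Y$. ∎

### The construction

Let $F$ be Quillen's $p$-typical formal group law over $MU_*$, so that $[p]_F(Z)=\sum^Fv_iZ^{p^i}$. Over any $MU_*$-algebra, a $p$-typical curve of $F$ is uniquely of the form
$$\langle y_0,y_1,\dots\rangle=\sum\nolimits^F_jy_jZ^{p^j}.$$
These curves form a group under $+_F$. Define polynomials $r_m$ by
$$p\cdot\langle y_0,y_1,\dots\rangle=\langle r_0,r_1,\dots\rangle.$$
Give $y_j$ degree $2p^j-2$ and weight $p^j$. Then $r_m$ has degree $2p^m-2$ and weight $p^m$. Since $F$ is additive modulo $I$,
$$r_m\equiv\sum_{i=0}^mv_i\,y_{m-i}^{p^i}\pmod{I^2}.\tag{5.1}$$
The definition also gives
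$$r_m(1,0,0,\dots)=v_m,\qquad r_m(0,y_1,y_2,\dots)=r_{m-1}(y_1,y_2,\dots).\tag{5.2}$$

**Definition.** Let $\mathcal B_n(k)$ be the weight $k$ part of $MU[y_0,y_1,\dots]/(r_{n+1},r_{n+2},\dots)$.

This definition is suggested by the Ravenel–Wilson relation and by Goerss's calculation of $E_*\Omega^2S^3$ [Go].

Write $\tau_m$ for the cell attached along $r_m$. Since $y_0$ has degree $0$ and weight $1$, the cells of $\mathcal B_n(k)$ are those stated in Theorem D. By (5.1), the attaching maps agree to first order with the formula $Q_i\tau_m=x_{m-i}^{p^i}$.

The colimit along multiplication by $y_0$ is the cofibre of $y_0-1$. Hence
$$\operatorname{colim}_k\mathcal B_n(k)\simeq MU[y_1,y_2,\dots]/(r_m(1,y))_{m>n}.\tag{5.3}$$

Let $\sigma_j$, for $j\ge1$, be variables of degree $2p^j-2$. Then $|\sigma_{j+1}|=|y_j|+2(p-1)p^j$. So (5.2) gives
$$X:=MU[\sigma_1,\sigma_2,\dots]/(r_m(0,\sigma))_{m>n}\simeq\bigvee_k\Sigma^{2(p-1)k}\mathcal B_{n-1}(k).\tag{5.4}$$

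## 6. Proof of Theorem D(1)

Extend the $v_i$ to polynomial generators of $MU_*$. Let $\mathfrak j$ be the sequence of all these generators except $v_1,\dots,v_n$, and take $R=MU/\mathfrak j$ as our model of $BP\langle n\rangle$. Put
$$A=MU^\wedge_p,\qquad B=A[y_1,y_2,\dots]/(r_m(1,y))_{m>n}.$$
By (5.3), we must construct an $A$-module equivalence $B\simeq A\wedge R$.

Write $w_i=\eta_R(v_i)$, with $w_0=p$. Then
$$\Lambda:=\pi_*(A\wedge R)=\mathbb Z_p[w_1,\dots,w_n][c_1,c_2,\dots],\qquad|c_j|=2j.$$
We use these standard facts [Ra, Appendix A2].

- The ideal $I\Lambda$ equals $(w_0,\dots,w_n)$.
- The classes $t_j$ generate $\Lambda$ as an $A_*$-algebra.
- The law $G=\eta_RF$ is defined over $\mathbb Z_p[w_1,\dots,w_n]$, and $\theta(Z)=\sum^Ft_jZ^{p^j}$ is a strict isomorphism $G\to F$.

**Step 1: a change of variables.** Over $\Lambda[x_1,x_2,\dots]$, put $\xi(Z)=\sum^G_{j\ge0}x_jZ^{p^j}$ with $x_0=1$. Define $y_j(x)$ and $\rho_m$ by
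$$\theta(\xi(Z))=\langle1,y_1(x),y_2(x),\dots\rangle,\qquad\rho_m=r_m(1,y(x)).$$
Then $y_j(0)=t_j$, and
$$\sum\nolimits^F\rho_mZ^{p^m}=\theta\big([p]_G\,\xi(Z)\big).\tag{6.1}$$
Reducing modulo $I^2$ gives
$$\rho_m\equiv\sum_{i=0}^nw_i\,x_{m-i}^{p^i}\pmod{I^2}\qquad(m>n).\tag{6.2}$$

Give $w_i$ *order* $p^i$, including $w_0=p$. Give $x_j$ order $p^j-1$ and $c_j$ order $0$. Let $\mathrm{Fil}^N\subset\Lambda[x]$ be the ideal spanned by the monomials of order at least $N$. We claim that
$$\rho_m\in\mathrm{Fil}^{p^m}.\tag{6.3}$$

Call a series without constant term *small* if its coefficient of $Z^j$ lies in $\mathrm{Fil}^j$ for all $j$. The coefficient of $Z^j$ in $[p]_G\xi(Z)$ has degree $2j-2$, involves no $c_l$, and lies in $(w_0,\dots,w_n)$. The order of a monomial in the $w_i$ and $x_l$ is half its degree plus its number of factors $w_i$. So this series is small.

Small series are closed under $\theta$ and under $F$-sums and differences. Hence (6.1) is small. Subtracting its terms one at a time proves (6.3).

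**Step 2: making order a grading.** Let
$$Q=(A\wedge MU)[h,u_0,\dots,u_n],\qquad|h|=0,\quad|u_i|=2p^i-2.$$
Grade $Q$ by order, with $A\wedge MU$ in order $0$, $h$ in order $-1$, and $u_i$ in order $p^i$.

The sequence $\mathfrak j'=(\eta_R\mathfrak j,\ h^{p^i}u_i-w_i)$, where $0\le i\le n$, is homogeneous and regular. Put $\mathcal L=Q/\mathfrak j'$. Then
$$\mathcal L_*=\mathbb Z_p[h,u_0,\dots,u_n,c_1,c_2,\dots]/(hu_0-p).$$
The natural map $A\wedge R\to Y:=\mathcal L/(h-1)$ is an isomorphism on homotopy groups.

Let $\mathfrak u=(u_0,\dots,u_n)$. In each fixed degree and order, $\mathcal L_*$ is a finitely generated $\mathbb Z_p$-module, and its $\mathfrak u$-adic topology is the $p$-adic one. Also
$$\operatorname{gr}_{\mathfrak u}\mathcal L_*=\mathbb F_p[h,c_1,c_2,\dots][u_0,\dots,u_n].$$

By (6.2) and (6.3), the difference $\rho_m-\sum_i w_ix_{m-i}^{p^i}$ is a sum of unit multiples of monomials of order at least $p^m$, each having at least two factors $w_i$. In this expression for $\rho_m$, replace each $w_i$ by $u_i$, and multiply each monomial of order $N$ by $h^{N-p^m}$. This gives a lift $\tilde\rho_m\in Q_*[x]$, homogeneous of order $p^m$, with
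$$\tilde\rho_m\equiv\sum_{i=0}^nu_i\,x_{m-i}^{p^i}\pmod{\mathfrak u^2}.\tag{6.4}$$

**Step 3: obstruction theory.** Let $\mathcal N=Q[x]/(\tilde\rho_m)_{m>n}$. Filter it by the number of cells $\tau_m$. The filtration quotients are free $Q$-modules, and the resulting chain complex is the Koszul complex of $\tilde\rho$.

Let $\mathcal D^\bullet$ be the complex of order-preserving cochains on it with values in $\mathcal L_*$, in any fixed internal degree. Let $F^s\mathcal D^\bullet$ consist of the cochains with values in $\mathfrak u^s$. This filtration is complete and separated.

By (6.4), the differential raises $s$ by one. Its leading term is the differential of the complexes $C_k$, with $u_i$ in place of $v_i$, extended over $\mathbb F_p[h,c]$.

A cochain of level $\lambda$ in $C_k$ raises order by $\lambda-k$. Since $h$ has order $-1$ and the $c_j$ have order $0$, the complex $\operatorname{gr}\mathcal D^\bullet$ is a product of homogeneous pieces of the $C_k$ with $\lambda\ge k$. By Theorem 2.1, these pieces are exact in positive cohomological degrees. Successive approximation gives:

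> For $i\ge1$, every cocycle in $F^s\mathcal D^i$ is the coboundary of an element of $F^{s-1}\mathcal D^{i-1}$, where $F^{-1}=F^0$.

Let $\mathrm{ev}\in\mathcal D^0$ be evaluation at $x=0$. By (6.4), $d(\mathrm{ev})\in F^2\mathcal D^1$. So there is a cocycle $\phi\in\mathcal D^0$ with $\phi\equiv\mathrm{ev}\pmod{\mathfrak u}$.

The cocycle $\phi$ defines a graded $Q$-module map $Q[x]\to\mathcal L$ that extends over the first filtration stage of $\mathcal N$. For $i\ge1$, the obstruction to passing from stage $i$ to stage $i+1$, keeping stage $i-1$ fixed, lies in $H^{i+1}(\mathcal D^\bullet)=0$. Thus $\phi$ extends to a map $\mathcal N\to\mathcal L$.

**Step 4: the equivalence.** Forget the order grading, and lift each $y_j(x)$ to $Q_*[x]$. Lemma 5.1 gives the first and last of the $A$-module maps
$$B\longrightarrow\mathcal N/(\mathfrak j',h-1)\xrightarrow{\ \phi\ }Y/(\mathfrak j',h-1)\longrightarrow Y\simeq A\wedge R.$$
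Modulo $I$, the composite sends $y^e$ to $y(0)^e=t^e$. By graded Nakayama, $\pi_*B\to\Lambda$ is onto.

By (5.2) and degree considerations, the elements $r_m(1,y)$ with $m>n$ can replace the corresponding $v_m$ as polynomial generators of $A_*[y]$. So $\pi_*B$ is a polynomial ring over $\mathbb Z_p$ on the $y_j$ and the generators of $A_*$ other than $v_{n+1},v_{n+2},\dots$.

These generators have the same degrees as $w_1,\dots,w_n,c_1,c_2,\dots$. Thus $\pi_*B$ and $\Lambda$ are free of the same finite rank in each degree, and the surjection is an isomorphism. ∎

## 7. Proof of Theorem D(2)

Put $\widehat E=A\wedge_{MU}E$. Section 6 and the hypothesis on $E$ give an $A$-module map $\pi:B\to\widehat E$ with $\pi(1)\equiv1\pmod p$. We first show that
$$\widehat E\wedge_{MU}X\simeq\widehat E\wedge_AB.$$

The module $B$ describes curves with $y_0=1$, and $X$ describes curves with $y_0=0$. So we subtract two curves of the first kind. The difference fails to satisfy the equations of $X$ because of Witt vector carries. We correct it after adjoining $p$-th roots.

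Recall from Cartier theory [Ha] that $p$-typical curves form a module over the Witt ring of the base, naturally in the base. The Teichmüller element $[c]$ acts by $\gamma(Z)\mapsto\gamma(cZ)$. There is also an additive operator $V\gamma(Z)=\gamma(Z^p)$. With $\gamma_0(Z)=Z$, we have $\langle y_0,y_1,\dots\rangle=\sum V^j[y_j]\gamma_0$.

In the Witt ring of $\mathbb Z[\alpha,\beta]$, the element $[\alpha]-[\beta]-[\alpha-\beta]$ is the Verschiebung of some $\kappa(\alpha,\beta)$ with $\kappa(0,0)=0$. Applying Frobenius gives the familiar identity
$$[\alpha^p]-[\beta^p]-p\,\kappa(\alpha,\beta)=[(\alpha-\beta)^p].\tag{7.1}$$

**Step 1: auxiliary variables.** Let $A'=A[z_{n+1},z_{n+2},\dots]$ with $|z_m|=2p^m-2$. Put
$$B'=A'[y]/(r_m(1,y)-z_m)_{m>n},\qquad X'=A'[\sigma]/(r_m(0,\sigma)-z_m)_{m>n}.$$
As $A$-modules, these are free on the monomials $y^e$ and $\sigma^e$ respectively. Base change along $A'\to A$, $z_m\mapsto0$, turns them into $B$ and $A\wedge_{MU}X$.

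Let $P=A'[y,y']$, and let $f$ be the sequence $(r_m(1,y)-z_m,\ r_m(1,y'))_{m>n}$. Then $P/f=B'\wedge_AB$.

Let $P'=P[\mu^{\pm1},\alpha_1,\beta_1,\dots,\alpha_n,\beta_n]$, with $|\mu|=2$ and $|\alpha_j|=|\beta_j|=0$. Let $g$ be the sequence
$$\mu^{p^j-1}\alpha_j^p-r_j(1,y),\qquad\mu^{p^j-1}\beta_j^p-r_j(1,y')\qquad(1\le j\le n).$$
Then $P'/g$ is a free $P$-module on the monomials in $\mu^{\pm1},\alpha_j,\beta_j$ in which each $\alpha_j$ and $\beta_j$ has exponent less than $p$.

Let $\mathrm{pr}:P'/g\to P$ be the projection to the basis element $1$. Since each $r_j$ lies in $I$, the map $\mathrm{pr}$ sends the ideal generated by the $\alpha_j$ and $\beta_j$ into $IP_*$.

**Step 2: the corrected difference.** Define an $A'_*$-algebra map $\varphi:A'_*[\sigma]\to P'_*$ by
$$\langle0,\varphi(\sigma_1),\varphi(\sigma_2),\dots\rangle=\langle1,y\rangle-\langle1,y'\rangle-\sum_{j=1}^nV^j[\mu^{p^j-1}]\,\kappa(\alpha_j,\beta_j)\,\gamma_0.$$
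With $|Z|=-2$, every curve here is homogeneous of degree $-2$. So $\varphi$ preserves degrees.

Multiply this equation by $p$ and reduce modulo $(f,g)$. The terms with $j=0$ cancel, because $r_0(1,y)=r_0(1,y')=p$. By (7.1), the right side becomes
$$\sum_{j=1}^nV^j\big[\mu^{p^j-1}(\alpha_j-\beta_j)^p\big]\gamma_0+\sum_{m>n}V^m[z_m]\gamma_0.$$
The coordinates of a curve are unique. Hence $\varphi(r_m(0,\sigma)-z_m)\in(f,g)$ for $m>n$.

Lemma 5.1(3), applied over $A'$, gives the first of the $A'$-module maps
$$X'\longrightarrow P'/(f,g)\xrightarrow{\ \mathrm{pr}\ }B'\wedge_AB\xrightarrow{1\wedge\pi}B'\wedge_A\widehat E.$$
Modulo $I$ and all $\alpha_j,\beta_j$, we have $\varphi(\sigma_l)\equiv y_l-y'_l$. So the first two maps send $\sigma^e$ to $(y-y')^e$ modulo $I$.

**Step 3: invertibility.** Extend the composite to an $(\widehat E\wedge_AA')$-module map
$$\Psi:\widehat E\wedge_AX'\longrightarrow\widehat E\wedge_AB'.$$
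Both sides are free $\widehat E$-modules. Since $\widehat E$ is connective, the coefficient of $y^{e'}$ in $\Psi(\sigma^e)$ vanishes when $|y^{e'}|>|\sigma^e|$. When the degrees are equal, Step 2 shows that it is congruent to $\delta_{e,e'}$ modulo $p$.

So the matrix of $\Psi$ is block triangular. Its diagonal blocks are finite and congruent to the identity modulo $p$. They are invertible because $\pi_0\widehat E$ is a finite $\mathbb Z_p$-algebra. Thus $\Psi$ is an equivalence.

Base change along $A'\to A$, together with Section 6, gives
$$\widehat E\wedge_{MU}X\simeq\widehat E\wedge_AB\simeq\widehat E\wedge R.\tag{7.2}$$

**Step 4: removing the completion.** By (5.4), $X$ is the wedge of the finite $MU$-modules $X_k=\Sigma^{2(p-1)k}\mathcal B_{n-1}(k)$. Therefore
$$[X_k,\widehat E\wedge R]_{MU}=[X_k,E\wedge R]_{MU}\otimes\mathbb Z_p.$$
For each $k$, choose a map $X_k\to E\wedge R$ congruent modulo $p$ to the restriction of (7.2). Together these define an $E$-module map $E\wedge_{MU}X\to E\wedge R$.

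On homotopy groups tensored with $\mathbb Z_p$, this map differs from an isomorphism by $p$ times a homomorphism. The groups are finitely generated, so by Nakayama it is an isomorphism. Since $\mathbb Z_p$ is faithfully flat over $\mathbb Z_{(p)}$, the map is an equivalence. By (5.4), it is the required splitting. ∎

## References

- [AL] V. Angeltveit and J. A. Lind, *Uniqueness of BP⟨n⟩*, arXiv:1501.01448.
- [AP] J. F. Adams and S. B. Priddy, *Uniqueness of BSO*, Math. Proc. Cambridge Philos. Soc. 80 (1976).
- [Cu] D. Culver, *On BP⟨2⟩-cooperations*, arXiv:1708.03001; *The BP⟨2⟩-cooperations algebra at odd primes*, arXiv:1809.06898.
- [Go] P. Goerss, *Hopf rings, Dieudonné modules, and $E_*\Omega^2S^3$*, Contemp. Math. 239 (1999).
- [Ha] M. Hazewinkel, *Formal Groups and Applications*, Academic Press, 1978.
- [Ho] M. Hochster, *Rings of invariants of tori, Cohen–Macaulay rings generated by monomials, and polytopes*, Ann. of Math. 96 (1972).
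- [HW] J. Hahn and D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. 196 (2022).
- [Ka] R. Kane, *Operations in connective K-theory*, Mem. Amer. Math. Soc. 254 (1981).
- [Le] D. J. Lee, *Uniqueness of p-local truncated Brown–Peterson spectra*, arXiv:2405.00889.
- [Ma] M. Mahowald, *bo-resolutions*, Pacific J. Math. 92 (1981).
- [MPT] J. Morris, S. Petersen and E. Tatum, *Splittings of truncated motivic Brown–Peterson cooperations algebras*, arXiv:2509.19542.
- [Ra] D. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, Academic Press, 1986.
- [St] N. Strickland, *Products on MU-modules*, Trans. Amer. Math. Soc. 351 (1999).
- [Ta] E. Tatum, *On a spectrum-level splitting of the BP⟨2⟩-cooperations algebra*, arXiv:2208.11772.
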